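\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,square]{natbib}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Descend}{\textup{\textsc{Descend}}}
\newcommand{\Probe}{\textup{\textsc{Probe}}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\sm}{sm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}

\title{The Query Complexity of Finding Stationary Points\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many evaluations of a smooth non-convex function are needed to find a point where its gradient has norm at most $\eps$? The answer is known in dimensions one and two, and when the dimension is a large enough polynomial in $1/\eps$. We answer the question for randomized algorithms in dimension three, where the exponent turns out to be irrational. Let $\gamma=(\sqrt{13}-1)/2\approx1.303$. We prove the following.
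\begin{enumerate}
\item Finding an $\eps$-stationary point on $\R^3$ has query complexity $\eps^{-\gamma+o(1)}$. The exponent was known to lie between $1$ and $2$.
\item Finding an $\eps$-KKT point on $[0,1]^3$ has query complexity $\eps^{-(2-\gamma)+o(1)}$, where $2-\gamma\approx0.697$. The exponent was known to lie between $1/2$ and $1$.
\item The upper bounds use function values only, and the lower bounds hold for every local oracle.
\end{enumerate}
For randomized algorithms, this settles the three-dimensional case of an open problem of \citet{HZ}. It also proves a lower bound conjectured by \citet{BM}.
\end{abstract}

\section{Introduction}

Let $f:\R^d\to\R$ be bounded below and have a Lipschitz gradient. Without convexity one cannot hope to minimize $f$ efficiently. The usual goal is instead an \emph{$\eps$-stationary point}, that is, a point $x$ with
\[
\|\nabla f(x)\|_2\le\eps .
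\]
On the cube $[0,1]^d$ the corresponding goal is an \emph{$\eps$-KKT point}. Gradient descent needs $O(\eps^{-2})$ queries, and \citet{CDHS} proved that this is optimal when $d$ is a large enough polynomial in $1/\eps$.

The study of fixed dimension goes back to \citet{V}. For $d=1$, logarithmically many queries suffice \citep{CBS}. For $d=2$, the deterministic complexity is $\Theta(\eps^{-1})$ in the plane and $\Theta(\eps^{-1/2})$ in the square \citep{V,BM,HZ}. \citet{HZ} ask for the complexity in fixed dimension $d\ge3$, with and without constraints, and single out $d=3$.

\begin{description}
\item[Question 1:] \emph{How many queries are needed to find an $\eps$-stationary point on $\R^3$?}
\item[Question 2:] \emph{How many queries are needed to find an $\eps$-KKT point on $[0,1]^3$?}
\end{description}

The literature gives the following bounds for $d=3$.
\begin{itemize}
\item On the cube, \citet{V} used $O(\eps^{-6/5})$ queries. \citet{BM} improved this to $O(\eps^{-1}\log(1/\eps))$, and \citet{HZ} to $O(\eps^{-1})$.
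\item On $\R^3$, the algorithm of \citet{HZ} uses $O(\eps^{-2})$ queries, as does gradient descent.
\item The lower bounds, of order $\eps^{-1}$ and $\eps^{-1/2}$ up to logarithms, come from dimension two. \citet{BM} conjectured a lower bound of $\Omega(\eps^{-0.6})$ on the cube, and expected their algorithm to be suboptimal.
\item \citet{ZHTS} study algorithms with few rounds of queries. \citet{ZSS} study higher-order smoothness and gradient-only oracles. For Lipschitz gradients and $d=3$, their exponents are again $2$ and $1$.
\end{itemize}

\subsection{Our Results}

Let $\gamma=(\sqrt{13}-1)/2$ be the positive root of $\gamma(\gamma+1)=3$. For every $\delta>0$ we prove the following.

\begin{enumerate}
\item \textbf{Lower bounds (Theorem~\ref{thm:lower}).} Every randomized algorithm with a local oracle needs $\Omega(\eps^{-\gamma+\delta})$ queries on $\R^3$, and $\Omega(\eps^{-(2-\gamma)+\delta})$ queries on $[0,1]^3$.
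\item \textbf{Matching algorithms (Theorems~\ref{thm:unconstrained} and~\ref{thm:constrained}).} There are randomized zero-order algorithms that use $O(\eps^{-\gamma-\delta})$ queries on $\R^3$, and $O(\eps^{-(2-\gamma)-\delta})$ queries on $[0,1]^3$.
\end{enumerate}

Together these answer Questions 1 and 2 for randomized algorithms, up to a factor $\eps^{-o(1)}$. They also confirm both predictions of \citet{BM}.

Both proofs are recursive. A hard instance contains many smaller hard instances, and the algorithm calls a slower algorithm at two smaller scales. The two recursions are different, but they have the same fixed point.

We use several known ideas. The algorithm builds on the random sampling of \citet{Al}, on the grid warm start of \citet{V}, and on the notion of unreachable points of \citet{HZ}, which refines the trapping argument of \citet{BM}. The lower bound hides a descending path, as in \citet{V}. The path has a clock coordinate, as in \citet{Z}. It follows an unpredictable walk \citep{BPP,HM}, as in \citet{BM}, and we analyze it by a coupling form of the relational adversary method of \citet{Aa}. The new ingredients are the nesting of hard instances inside flat pits, and the trade-off between sampling a sublevel set and crossing it. All proofs are self-contained.

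\subsection{Open Questions}

\begin{enumerate}
\item What is the deterministic complexity for $d=3$? Our lower bounds apply to it, but our algorithms are randomized.
\item Is the exponent on $\R^d$ the positive root of $\gamma(\gamma+1)=d$ also for $d=4$ and $d=5$? The volume count of Section~\ref{sec:lower} suggests this value, but we prove neither bound.
\item Our hard functions on $\R^3$ are bounded below but not above. Is the problem easier for functions that are bounded on both sides?
\end{enumerate}

\section{Preliminaries}

\noindent\textbf{Notation.} We write $A\asymp B$ for $A=\Theta(B)$ and $A\ll B$ for $A=o(B)$. The symbols $\tO$ and $\tOm$ hide polylogarithmic factors. Hidden constants, and the powers of the logarithms, may depend on $\delta$. We put $\alpha^*=\gamma/2\approx0.651$, so that
\begin{equation}\label{eq:alpha}
4(\alpha^*)^2+2\alpha^*=3
\qquad\text{and}\qquad
\frac{6\alpha^*}{4\alpha^*+3}=2-\gamma .
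\end{equation}

\noindent\textbf{The two problems.} A function is \emph{$L$-smooth} if its gradient is $L$-Lipschitz. In the \emph{unconstrained problem}, $f:\R^3\to\R$ is $1$-smooth, $f(0)-\inf f\le1$, and we seek an $\eps$-stationary point.

In the \emph{constrained problem}, $f:[0,1]^3\to\R$ is $1$-smooth, and we seek an $\eps$-KKT point. This is a point $x$ whose projected gradient has norm at most $\eps$. The $i$th entry of the projected gradient is $\min\{0,\partial_if(x)\}$ if $x_i=0$, is $\max\{0,\partial_if(x)\}$ if $x_i=1$, and is $\partial_if(x)$ otherwise. At an $\eps$-KKT point, the derivative in every feasible unit direction is at least $-\eps$.
\medskip

\noindent\textbf{Query complexity.} A \emph{zero-order} oracle returns $f(x)$. An oracle is \emph{local} if it gives the same answer at $x$ for any two functions that agree near $x$. For example, it may return all derivatives that exist at $x$. The randomized query complexity is the least number of queries with which some algorithm succeeds with probability at least $2/3$ on every input. Our algorithms never err, and we bound their expected number of queries. By Markov's inequality this suffices.

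\section{Query Lower Bounds in Three Dimensions}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Fix $\delta>0$ and any local oracle. The randomized query complexity is $\Omega(\eps^{-\gamma+\delta})$ for the unconstrained problem and $\Omega(\eps^{-(2-\gamma)+\delta})$ for the constrained problem.
\end{theorem}

The full proof is in Appendix~\ref{app:lower}. Here we explain the construction and the origin of the exponent.
\medskip

\noindent\emph{High-level proof sketch.} Rescale so that the smoothness and the target gradient norm are constants. The function may then drop by $T\asymp\eps^{-2}$. Call the first coordinate $t$, and start from the background function $t$. We carve into it a \emph{trail} along which the function equals $-t$, so that the only stationary points are at the far end. A trail of depth $T$ must have width $w=\sqrt T$, so it can be followed with $T/w=\sqrt T$ queries. This is the two-dimensional bound.

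To slow the algorithm down, we lead the trail through \emph{pits}. A pit is a depression of volume $qw^3$ with a flat floor. On the floor, the trail lies only $h\ll T$ below its surroundings, so it can be much thinner. There it runs through a smaller hard instance, which costs $q$ queries. It then leaves the pit through one of $q$ possible exits.

The next pit is placed at random in a \emph{room} of volume $q^2w^3$, so finding it blindly also costs $q$ queries. A room has side $s=q^{2/3}w$ and the trail crosses $T/s$ rooms. The total cost is therefore $qT/s=q^{1/3}\sqrt T$.

It remains to choose $q$. Suppose that instances of depth $h$ cost $q=h^\alpha$ queries. Such an instance occupies volume $q^2h^{3/2}$, so it fits in the pit if $q\le(T/h)^{3/2}$. At equality, the new exponent is
\[
\frac12+\frac{\alpha}{3+2\alpha},
\]
and the fixed point of this map is $\alpha^*$. For the constrained problem, we wind the whole instance along a helix inside a cube of comparable volume.

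\section{The Sample and Flood Algorithm}

\begin{theorem}\label{thm:unconstrained}
For every $\delta>0$, a randomized zero-order algorithm solves the unconstrained problem with $O(\eps^{-\gamma-\delta})$ queries in expectation.
\end{theorem}

\begin{theorem}\label{thm:constrained}
For every $\delta>0$, a randomized zero-order algorithm solves the constrained problem with $O(\eps^{-(2-\gamma)-\delta})$ queries in expectation.
\end{theorem}

\subsection{Overview of the algorithm}

After rescaling, the task is to decrease $f$ by $T$ or to find an approximate local minimum. Suppose that we can do this with $T^\alpha$ queries. We show how to lower the exponent whenever $\alpha>\alpha^*$.

\paragraph{Initialization.} We use two grids: \emph{cells} of side $\sqrt h$, and \emph{tiles} of side $\sqrt H$. A tile contains $k=(H/h)^{3/2}$ cells. The relevant region has $M\asymp T/\sqrt h$ cells per side, and our budget is about $M$ queries. We sample about $M$ tiles, move to the best point found, and descend by a further $\Theta(H)$. All points of later interest then lie in a union $U$ of tiles that has only $M^2$ cells. We can test membership in $U$, but $U$ is too sparse to sample from directly.

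\paragraph{Flooding.} From the current point we explore adjacent cells of low value. Either we get far away and gain a lot, or we enclose a solution. The exploration can cross a connected piece of $U$ in a cube without looking at its interior. It traces the tiles of the piece, and then inspects the cells where the piece meets the boundary of the cube. For a piece with $V$ cells in a cube of side $\rho\le k$, this costs about $V/\rho$.

\paragraph{Light and heavy cubes.} If $U$ has at most $\rho^2$ cells in such a cube, we cross the cube with $\rho$ queries, which is within budget. If $U$ has more, then $\rho$ random queries find a point of $U$ in the cube. A recursive random probe can then search the cube from afar and let us jump past it. In dimension three these two thresholds coincide. For cubes of side larger than $k$, we run the probe in the background while we flood.

\paragraph{Parameters.} We make one descent by $\Theta(H)$ and $O(M/k)$ descents by $\Theta(h)$. So we need $H^\alpha\asymp M$ and $h^\alpha\asymp k$. These two conditions determine the new exponent.

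\subsection{Formal presentation of the algorithm}

We work on a \emph{box} $X\subseteq\Z^3$, that is, a product of possibly infinite intervals. In this section $|\cdot|$ is the $\ell_1$-norm, and points at distance $1$ are \emph{neighbors}. Call $f:X\to\R$ \emph{semiconcave} if
\[
f(x+e_i)+f(x-e_i)-2f(x)\le1
\]
whenever the three points lie in $X$. A point $x$ is an \emph{$\eta$-solution} if $f(y)>f(x)-\eta$ for all its neighbors $y\in X$.

\begin{definition}
An exponent $\alpha$ is \emph{achievable} if for every $\eta\in(0,1]$ there are a constant $C_0$ and a randomized algorithm $\Descend(x,T)$ with the following property. For every box $X$, semiconcave $f$, point $x\in X$ and $T\ge1$, it makes at most $C_0T^\alpha$ queries in expectation, and returns either
\begin{itemize}[noitemsep]
\item an $\eta$-solution $x'$ with $f(x')\le f(x)$, or
\item a point $x'$ with $f(x')\le f(x)-T$ and $|x'-x|\le C_0T$.
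\end{itemize}
\end{definition}

Greedy descent shows that $1$ is achievable. The main step is the following.

\begin{lemma}\label{lem:main}
If $\alpha\in[\alpha^*,1]$ is achievable, then so is every exponent larger than
\[
\alpha'=\frac{4\alpha^2+6\alpha}{4\alpha^2+6\alpha+3}.
\]
\end{lemma}

We first prove three simple lemmas.

\begin{lemma}\label{lem:corners}
Let $g/2$ be semiconcave on a box with at most $r$ points per side. Then some corner of the box has value at most $\min g+r^2$.
\end{lemma}

\begin{proof}
Along an axis-parallel segment, $g(t)-t^2$ is concave. So $g$ is at least the smaller endpoint value minus $r^2/4$. Apply this once in each coordinate.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $g$ be semiconcave. Let $\Omega\subseteq\{g<c\}$ be such that every neighbor $u$ of a point of $\Omega$ with $g(u)<c$ lies in $\Omega$. Define $\tilde g=g$ on $\Omega$ and $\tilde g=c$ elsewhere. Then $\tilde g$ is semiconcave, and every $\eta$-solution of $\tilde g$ in $\Omega$ is an $\eta$-solution of $g$.
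\end{lemma}

\begin{proof}
At the neighbors of a point of $\Omega$ we have $\tilde g\le g$. This gives both claims at points of $\Omega$. Every other point maximizes $\tilde g$, so its second differences are nonpositive.
\end{proof}

\begin{lemma}\label{lem:box}
Let $\alpha$ be achievable and fix $\eta$. Let $f$ be semiconcave on a box $X$ with at most $n$ points per side, let $x\in X$, and let $1\le r\le n$ be an integer. An $\eta$-solution of value at most $f(x)$ can be found with $O((n/r)^{3/2}+r^{2\alpha})$ queries in expectation.
\end{lemma}

\begin{proof}
Cut $X$ into a grid of $N=O((n/r)^3)$ boxes with at most $r$ points per side. Query the corners of $\lceil\sqrt N\rceil$ random boxes, and let $y$ be the lowest among these corners and $x$. Call a box \emph{good} if it has a corner strictly lower than $y$. The expected number of good boxes is at most $\sum_{i=1}^N(1-i/N)^{\sqrt N}\le\sqrt N$.

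Let $x'=\Descend(y,r^2+1)$. If it is a solution, we are done. Otherwise $f(x')<c:=f(y)-r^2$. By Lemma~\ref{lem:corners}, every point of $\{f<c\}$ lies in a good box. Find the connected component $W$ of good boxes that contains $x'$, by breadth-first search. Then Lemma~\ref{lem:restrict} applies to $\Omega=W\cap\{f<c\}$.

Let $y'$ be the lowest among $x'$ and the corners of the boxes of $W$. Then $y'\in\Omega$, and $\tilde f\ge f(y')-r^2$ everywhere. So $\Descend(y',r^2+1)$, run on $\tilde f$, must return a solution. Its value is less than $c$, so it lies in $\Omega$.
\end{proof}

We now describe the algorithm of Lemma~\ref{lem:main}. Its input is a point $x_0$ and a number $T$, which we may assume to be large. From here on, $\Descend$ is the algorithm with exponent $\alpha$, and $C_0$ is its constant.

\paragraph{Reachable points.} Let $\theta=\min\{\eta/2,1/(2C_0)\}$ and
\[
g_x(u)=f(u)+\theta|u-x| .
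\]
The function $g_x/2$ is semiconcave. Write $u\preceq x$ if $g_x(u)\le f(x)$. This relation is transitive. It is the negation of unreachability in \citet{HZ}.

Suppose that $x'=\Descend(y,10D)$ is not a solution. Then $g_y(x')\le f(y)-5D$. For $x\preceq x'$, the triangle inequality gives $g_y(x)\le g_y(x')$ and $g_y(u)\le g_x(u)-f(x)+g_y(x)$. Hence
\begin{equation}\label{eq:drop}
g_y(u)-f(y)\le g_x(u)-f(x)-5D\qquad\text{for all }x\preceq x'\text{ and all }u.
\end{equation}

\paragraph{Cells, tiles and cubes.} Choose powers of two $a,b,M$ such that, with $h=a^2$, $H=a^2b^2$ and $k=b^3$,
\[
k\asymp h^\alpha,\qquad M\asymp H^\alpha,\qquad 4T/\theta\le Ma\le8T/\theta .
\]
Thus $H\asymp h^{1+2\alpha/3}$ and $T\asymp h^{1/2+\alpha+2\alpha^2/3}$. It follows that $M\asymp T^{\alpha'}$ and $a\ll k\ll M$. Also $H=O(T)$, because $\alpha\ge\alpha^*$. Put $J=\log_2M$ and $R=\lceil\log^4T\rceil$.

The \emph{root} is a cube with $Ma$ lattice points per side, centered at $x_0$. Divide it into \emph{cells} with $a$ points per side. Cells are \emph{adjacent} if they share a face. From now on, a \emph{cube} of level $j\in\{0,\dots,J\}$ is a dyadic subcube of the root with $\rho=2^j$ cells per side. We call $\rho$ its side, and its eight subcubes of level $j-1$ its children. Cubes of side $b$ are \emph{tiles}. A cube is \emph{small} if $\rho\le k$, and \emph{big} otherwise.

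The corners of a cell or tile are those of its intersection with $X$. There are none if the intersection is empty. To \emph{evaluate} a cell or tile is to query its corners.

Let $B_j(z)$ be the cube of level $j$ that contains the cell $z$, and let $\partial B$ be the outer layer of cells of $B$. We give extra weight to cells on boundaries:
\[
\omega_j(z)=\sum_{i=0}^j2^i\,\mathbf 1\{z\in\partial B_i(z)\}.
\]
A cube $B$ of level $j$ has total weight $\rho^3\le\omega_j(B)\le6(J+1)\rho^3$. A \emph{draw} from $B$ is a random cell of $B$, chosen with probability proportional to $\omega_j$.

\paragraph{Initialization.} Make $RM$ draws from the root and evaluate their tiles. Among $x_0$ and the queried points, let $y_0$ be the lowest one with $y_0\preceq x_0$. Define
\[
U=\{\text{cells whose tile has a corner $u$ with }g_{y_0}(u)<f(y_0)\}.
\]
No drawn cell lies in $U$, by the choice of $y_0$. Membership in $U$ can be tested with eight queries. The first \emph{current point} is $x=\Descend(y_0,10H)$. We will check that each new current point is $\preceq$ the previous one.

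Given the current point $x$, a cell is \emph{low} if it lies in $U$ and has a corner $u$ with $g_x(u)\le f(x)+2h$. Such a corner is a \emph{witness}. Then
\begin{equation}\label{eq:low}
\text{every point $u\in X$ of the root with $g_x(u)<f(x)+1$ lies in a low cell.}
\end{equation}
Indeed, its cell has a witness by Lemma~\ref{lem:corners}. Its tile lies in $U$ by \eqref{eq:drop} with $D=H$, and Lemma~\ref{lem:corners} applied to $g_{y_0}$.

\paragraph{Pieces.} For a cube $B$ of level $j$, put $V(B)=\omega_j(U\cap B)$. Call $B$ \emph{light} if $V(B)\le\rho^2$, and \emph{heavy} otherwise. All cubes of level $0$ are light.

A \emph{piece} of a small cube $B$ is a connected component $A$ of $U\cap B$. Its \emph{price} is $\omega_j(A)/\rho$, and it is \emph{cheap} if its price is at most $\rho$. Every piece of a light cube is cheap.

To \emph{clear} $A$, evaluate the tiles that meet $A$ or are adjacent to it, the cells of $A\cap\partial B$, and the cells adjacent to these. This can be done by breadth-first search from any cell of $A$, and the set of queries does not depend on that cell. The number of queries is at most $C_1$ times the price, for an absolute constant $C_1\ge1$. To see this, note that the price is at least $\#(A\cap\partial B)$ and at least $\#A/k$. If $\rho\ge b$, then $A$ consists of $\#A/k$ tiles. If $\rho<b$, then $A=B$ lies in one tile.

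\paragraph{Probes and jobs.} For $z\in U$, the procedure $\Probe(z,j)$ does the following, where $B=B_j(z)$.
\begin{enumerate}[noitemsep]
\item If $B$ is small, start clearing the piece of $B$ that contains $z$, and stop after $C_1\rho$ queries.
\item If $j\ge1$, make two independent \emph{attempts}. An attempt makes up to $R\rho$ draws from $B$. If one of them lies in $U$, it calls $\Probe(z',j-1)$ on the first such draw $z'$.
\end{enumerate}
There are at most $2^{j-i}$ calls at level $i$, so a probe costs $O(RJ2^j)$ queries.

Each big cube $B$, of level $j$, has a \emph{job}: make $R\rho$ draws from $B$, and call $\Probe(z,j-1)$ for each draw $z$ that lies in $U$. Every job has its own random bits. A job is executed at most once, a little at a time.

\paragraph{Rounds.} After the initialization, the algorithm repeats the round below. It keeps all answers, and the progress of all jobs, from one round to the next. A piece is \emph{cleared} once all its clearing queries have been made. The algorithm stops as soon as $\Descend$ returns a solution, or one of the points $y_0,y,x$ has value at most $f(x_0)-T$. It then returns that point.

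\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{One round of Sample and Flood, with current point $x$}
\begin{enumerate}[leftmargin=*]
\item Set $W=\emptyset$. Make the cell of $x$ the only \emph{seed}, and clear all cheap pieces that contain it.
\item While there is a seed $z\notin W$, do the first of the following that applies.
\begin{enumerate}
\item If $z$ has a witness $y$ with $|y-x|\ge ka$, set $x=\Descend(y,10h)$ and end the round.
\item If $z$ lies in a cleared piece $A$ of some cube $B$, add $A$ to $W$. All low cells outside $B$ that are adjacent to $A$ become seeds.
\item Otherwise make a \emph{step}, charged to $z$. For each piece that contains $z$, make one of its missing clearing queries. For each big cube that contains $z$ and has an unfinished job, advance the job by $R^3$ queries.

If this finishes some jobs, consider $x$ and the corners of the cells that these jobs evaluated. Let $y$ be the lowest of these points with $y\preceq x$. Set $x=\Descend(y,10h)$ and end the round.
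\end{enumerate}
\item If all seeds lie in $W$, find a solution by Lemma~\ref{lem:trap} and stop.
\end{enumerate}
\end{minipage}}
\end{center}

We begin the analysis with the movement of the current point. Call a big cube \emph{visited} if some step is charged to one of its cells.

\begin{lemma}\label{lem:rounds}
Each new current point is $\preceq$ the previous one, and every chosen point $y$ has $f(y)\le f(x)$. There are $O(M/\rho)$ visited cubes of side $\rho$, and $O(M/k)$ rounds.
\end{lemma}

\begin{proof}
Let $x'=\Descend(y,10h)$ be the new current point. In case (c) we have $x'\preceq y\preceq x$. In case (a) we have $f(y)\le f(x)+2h-\theta ka\le f(x)$, since $a\ll k$. Moreover
\[
g_x(x')\le g_y(x')+\theta|x-y|\le g_x(y)-5h\le f(x),
\qquad
f(x')\le f(y)-10h\le f(x)-\theta ka .
\]
So there are $O(T/(ka))=O(M/k)$ rounds that end in case (a).

The current points at the starts of the rounds have values above $f(x_0)-T$. Hence the polygonal path from $x_0$ through them has length at most $T/\theta\le Ma/4$. All seeds and all cells of $W$ are within $O(ka)$ of this path. In particular they are far from the boundary of the root, and $O(M/\rho)$ cubes of side $\rho>k$ are visited. Summing over $\rho$, there are $O(M/k)$ jobs that ever start. This bounds the number of rounds that end in case (c).
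\end{proof}

\begin{lemma}\label{lem:trap}
If all seeds lie in $W$, then an $\eta$-solution of value at most $f(x)$ can be found with $O(M)$ queries in expectation.
\end{lemma}

\begin{proof}
Let $z$ be a low cell adjacent to a piece $A$ that was added to $W$. If $z$ lies in the cube of $A$, then $z\in A$. Otherwise $z$ became a seed. In both cases $z\in W$.

Let $\Omega$ be the set of points $u$ in the cells of $W$ with $g_x(u)<f(x)+1$. It contains $x$. By \eqref{eq:low}, Lemma~\ref{lem:restrict} applies to $g_x/2$ and $\Omega$. Take a box of side $O(ka)$ in $X$ that contains $\Omega$ and its neighbors. Apply Lemma~\ref{lem:box} to the restricted function on this box, from $x$, with $r=ab$ and tolerance $\eta/4$. This costs $O((k/b)^{3/2}+H^\alpha)=O(k+M)$ queries.

The result $v$ lies in $\Omega$, and $f(v)\le g_x(v)\le f(x)$. Its neighbors $u$ satisfy $g_x(u)>g_x(v)-\eta/2$. Hence $f(u)>f(v)-\eta/2-\theta\ge f(v)-\eta$.
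\end{proof}

It remains to count the steps. For $Z\subseteq U$ we define the \emph{content} of $Z$ in a cube $B$, a variant of dyadic Hausdorff content:
\[
\cont_B(Z)=
\begin{cases}
\text{total price of the pieces of $B$ that meet $Z\cap\partial B$}&\text{if $B$ is light and small},\\
0&\text{if $B$ is light and big},\\
\min\bigl\{V(B)/\rho,\ \sum_{B'}\cont_{B'}(Z)\bigr\}&\text{if $B$ is heavy}.
\end{cases}
\]
Here and below, $B'$ ranges over the children of $B$. We show that probes find sets of large content, and that sets of small content are cheap to flood. The first proof resembles the conductance bound for percolation on trees \citep{L}.

\begin{lemma}\label{lem:probe}
Let $p_j(z)$ be the probability that $\Probe(z,j)$ evaluates a cell of $Z$. For every cube $B$ of level $j$,
\[
I(B):=\frac1\rho\sum_{z\in U\cap B}\omega_j(z)p_j(z)\ \ge\ \frac{\cont_B(Z)}{2J+2}.
\]
\end{lemma}

\begin{proof}
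Let $\lambda=1-1/(2J+2)$, so that $\lambda^J\ge1/2$. We prove $I(B)\ge\lambda^j\cont_B(Z)/(j+1)$ by induction on $j$. We may assume that the content is positive. If $B$ is light and small, all its pieces are cheap. So $p_j=1$ on every piece that meets $Z\cap\partial B$, and $I(B)\ge\cont_B(Z)$.

Let $B$ be heavy, and put $P=V(B)/\rho$ and $S=\sum_{B'}I(B')$. A draw lies in $U$ with probability at least $1/(6(J+1)\rho)$. So an attempt finds a cell of $U$ with probability at least $\lambda$. That cell is distributed on $U\cap B$ in proportion to $\omega_j$, and $\omega_j\ge\omega_{j-1}$. Hence one attempt evaluates a cell of $Z$ with probability
\[
\pi\ge\frac{\lambda}{V(B)}\sum_{z\in U\cap B}\omega_{j-1}(z)p_{j-1}(z)=\frac{\lambda S}{2P}.
\]
For every $z\in U\cap B$ we get $p_j(z)\ge2\pi-\pi^2\ge2\pi/(1+2\pi)$. Using the induction hypothesis,
\[
\frac1{I(B)}\le\frac1P+\frac1{\lambda S}\le\frac{1+j\lambda^{-j}}{\cont_B(Z)}\le\frac{(j+1)\lambda^{-j}}{\cont_B(Z)}.\qedhere
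\]
\end{proof}

For a point $y\in X$ of the root, let $Z_y$ be the set of cells of $U$ that have a corner $u$ with $g_y(u)<f(y)$.

\begin{lemma}\label{lem:good}
With probability $1-T^{-\omega(1)}$, all of the following hold.
\begin{enumerate}[label=(\roman*),noitemsep]
\item The root is light.
\item The job of each big cube $B$ needs at most $\rho+V(B)/\rho$ steps to finish.
\item For every big cube $B$ and every $y$ with $\sum_{B'}\cont_{B'}(Z_y)\ge\rho$, the complete job of $B$ evaluates a cell of $Z_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are only $T^{O(1)}$ cubes and points $y$, so we can take union bounds over them.

For (i), define $U_y$ like $U$, with a fixed point $y$ in place of $y_0$. If $\omega_J(U_y)>M^2$, then the initial draws all miss $U_y$ with probability at most $\exp(-R/(6J+6))$. But they do all miss $U=U_{y_0}$.

Now condition on $U$. For (ii), the number of draws of the job that lie in $U$ is binomial, with mean at most $RV(B)/\rho^2$. By the Chernoff bound, it exceeds $2RV(B)/\rho^2+R$ with probability at most $e^{-R}$. Otherwise the job costs $O(R^2J(\rho+V(B)/\rho))$ queries, and $J\ll R$.

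For (iii), let $j$ be the level of $B$. By Lemma~\ref{lem:probe}, each draw of the job leads to a cell of $Z_y$ with probability at least
\[
\frac{\rho/2}{\omega_j(B)}\sum_{B'}I(B')\ge\frac1{24(J+1)^2\rho}.
\]
All $R\rho$ draws fail with probability at most $\exp(-R/(24(J+1)^2))$.
\end{proof}

\begin{lemma}\label{lem:steps}
If (i)--(iii) hold, the algorithm makes $O(JM)$ steps.
\end{lemma}

\begin{proof}
Let $\len(B)$ be three times the sum of the sides of all visited big cubes contained in $B$, including $B$ itself. Let $N_r(B)$ be the number of steps charged to cells of $B$ in round $r$ or later. We prove by induction on the level that
\begin{equation}\label{eq:steps}
N_r(B)\le C_1\bigl(\cont_B(Z)+\len(B)\bigr)
\end{equation}
for every $r$, and every $Z\subseteq U$ that contains all cells that are low in some round from $r$ on.

\emph{Small cubes.} Each step charged to a piece makes a new clearing query for it. So over the whole run, a piece is charged at most $C_1$ times its price. If $B$ is heavy, this gives $N_r(B)\le C_1V(B)/\rho$. Together with the sum of \eqref{eq:steps} over the children, this proves \eqref{eq:steps} for $B$.

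Now let $B$ be light, and let $A$ be a piece of $B$ that is charged in some round. It suffices to show that $A\cap\partial B$ contains a cell that is low in that round. Since $A$ is cheap and was not cleared at the start of the round, it does not contain the cell of $x$. So the first seed $z$ in $A$ was created from a piece $\hat A$ of a cube $\hat B$ with $z\notin\hat B$. The cell $z$ is adjacent to some $\hat z\in\hat A$. If $z\notin\partial B$, then $\hat z\in B$, and so $\hat z\in A$. Intersecting dyadic cubes are nested, so $\hat B\subset B$ and $\hat A\subseteq A$. But $\hat A$ contains an earlier seed, a contradiction. Thus $z\in\partial B$, and seeds are low.

\emph{Big cubes.} We may assume that $B$ is visited. By (ii), at most $\rho+V(B)/\rho$ steps are charged to $B$ until its job finishes. Suppose that it finishes, and let $y$ be the point chosen then. The job evaluated no cell of $Z_y$, since such a cell has a corner $u\preceq y\preceq x$ with $f(u)<f(y)$. By (iii), $\sum_{B'}\cont_{B'}(Z_y)<\rho$.

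By \eqref{eq:drop} with $D=h$, every cell that is low in a later round lies in $Z_y$. So we can apply \eqref{eq:steps} to the children, with $Z_y$, for all later rounds. This bounds the steps charged to $B$ over the whole run:
\[
N_1(B)\le\rho+\frac{V(B)}\rho+C_1\Bigl(\rho+\sum_{B'}\len(B')\Bigr).
\]
If $B$ is light, this is at most $C_1\len(B)$. If $B$ is heavy, it is at most $C_1(V(B)/\rho+\len(B))$. The sum of \eqref{eq:steps} over the children, with the given $r$ and $Z$, handles the other term of the minimum. This proves \eqref{eq:steps}.

The root is big, and it is light by (i). So the number of steps is at most $C_1\len(\text{root})$, which is $O(JM)$ by Lemma~\ref{lem:rounds}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
By Lemmas~\ref{lem:rounds} and~\ref{lem:trap}, a returned solution has value at most $f(x_0)$. Any other returned point has value at most $f(x_0)-T$. It lies within $10C_0H$ of the root, and hence within $O(T)$ of $x_0$.

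The initialization costs $O(RM+H^\alpha)=\tO(M)$ queries in expectation. Apart from its steps, a round costs $O(k+h^\alpha)=O(k)$, and there are $O(M/k)$ rounds. A step costs $O(JR^3)$. There are $O(JM)$ steps if (i)--(iii) hold. There are always at most $C_1M^3$ steps, because each cell of $U$ is a piece of price $1$. Including Lemma~\ref{lem:trap}, the expected total is $\tO(M)=\tO(T^{\alpha'})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unconstrained}]
The map $\alpha\mapsto\alpha'$ is continuous. By \eqref{eq:alpha}, $\alpha'<\alpha$ whenever $\alpha>\alpha^*$. So the infimum of the achievable exponents is at most $\alpha^*$, and every $\alpha>\alpha^*$ is achievable.

Let $\sigma=1/\lceil3/\eps\rceil$ and $\hat f(x)=f(\sigma x)/\sigma^2$ for $x\in\Z^3$. This function is semiconcave. If $x$ is a $1$-solution and $x\pm e_i$ is a neighbor, then smoothness gives
\begin{equation}\label{eq:solution}
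\pm\,\partial_if(\sigma x)>-3\sigma/2 .
\end{equation}
Hence $\|\nabla f(\sigma x)\|_2\le3\sigma\le\eps$. Since $\hat f(0)-\inf\hat f\le\sigma^{-2}$, the call $\Descend(0,\sigma^{-2}+1)$ must return a solution. It costs $O(\eps^{-2\alpha})$ queries, and $2\alpha^*=\gamma$.
\end{proof}

\subsection{Adapting the algorithm to the constrained setting}

\begin{proof}[Proof of Theorem~\ref{thm:constrained}]
Define $\hat f$ as above on $X=\{0,\dots,1/\sigma\}^3$. At a $1$-solution, \eqref{eq:solution} holds for every feasible coordinate direction, so we obtain an $\eps$-KKT point. Apply Lemma~\ref{lem:box} with $n=1/\sigma+1$ and $r=\lceil n^{3/(4\alpha+3)}\rceil$. The cost is $O(n^{6\alpha/(4\alpha+3)})$. Take $\alpha$ close to $\alpha^*$ and use \eqref{eq:alpha}.
\end{proof}

\appendix

\section{Query Lower Bounds -- Proof of Theorem~\ref{thm:lower}}\label{app:lower}

The notation of this appendix is independent of Section~4. Points are written $(t,y)\in\R\times\R^2$, and we call $t$ \emph{time}. The norm $|\cdot|$ is Euclidean. The scale $T$ tends to infinity, and $w=\sqrt T$. The recursion has a fixed depth, on which all constants may depend.

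A parameter \emph{moves} from $u$ to $v$ during $[t_0,t_1]$ if it equals $(1-\lambda)u+\lambda v$ there, where $\lambda=3r^2-2r^3$ and $r=(t-t_0)/(t_1-t_0)$. Its derivative vanishes at both ends. A parameter is constant whenever no motion is specified.

\subsection{Trails}

We use a smoothed minimum. For $G>0$ and $e\ge0$, let $\sm(G,e)=G\,\Xi(e/G)$, where
\[
\Xi(u)=
\begin{cases}
u&u\le1/2,\\
u-\tfrac12(u-\tfrac12)^2&1/2\le u\le3/2,\\
1&u\ge3/2.
\end{cases}
\]
Thus $0\le\sm(G,e)\le G$. It equals $e$ if $e\le G/2$, and $G$ if $e\ge3G/2$. By concavity, it is at least $2e/3$ if $e\le3G/2$.

The partial derivatives $\mu_1=\partial_G\sm$ and $\mu_2=\partial_e\sm$ are continuous and lie in $[0,1]$. For $u=e/G\in[1/2,3/2]$ they are
\begin{equation}\label{eq:mu}
\mu_1=\tfrac12(u^2-\tfrac14),\qquad\mu_2=\tfrac32-u.
\end{equation}
The second derivatives of $\sm$ are $O(1/G)$ in this range and vanish outside it. So the chain rule gives the following \emph{smoothness rule} for functions $G$ and $e$. Suppose that $|\nabla G|,|\nabla e|=O(\sqrt G)$ and $\nabla^2e=O(1)$ where $e\le2G$, and that $\nabla^2G=O(1)$ where $e\ge G/3$. Then $\sm(G,e)$ is $O(1)$-smooth. Bounds on second derivatives are understood almost everywhere.

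Given a \emph{center} $p(t)\in\R^2$ and a \emph{height} $G(t,y)$, define the \emph{trail}
\begin{equation}\label{eq:trail}
f(t,y)=-t+\sm\bigl(G(t,y),|y-p(t)|^2\bigr).
\end{equation}
Its \emph{tube} is the set $\{|y-p|^2\le3G/2\}$. Outside the tube, $f=G-t$. If $G\le6T$, the tube lies within $3w$ of the center. The trail is \emph{plain} if $G=2t$, and then $f=t$ outside the tube.

Let $\mathcal L=\partial_t+\langle\dot p,\nabla_y\rangle$ be the derivative along the motion of the center. The next lemma rules out stationary points.

\begin{lemma}\label{lem:gradient}
For every $K$ there is $c>0$ with the following property. The function \eqref{eq:trail} has $|\nabla f|>c$ at every point where $G\ge100$, $|\dot p|\le K$, and one of these conditions holds:
\begin{enumerate}[label=(\alph*),noitemsep]
\item the point is outside the tube, and $\partial_tG\ge2-K|\nabla_yG|$;
\item $|\mathcal LG-2|\le K|\nabla_yG|$ and $\langle\nabla_yG,y-p\rangle\ge0$;
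\item $\mathcal LG\ge2+|\nabla_yG|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|\nabla f|\le c$, with $c$ small. In case (a) we get $|\nabla_yG|\le c$ and $\partial_tf\ge1-Kc$, a contradiction. For the other cases we use
\[
\mathcal Lf=-1+\mu_1\mathcal LG,\qquad\nabla_yf=\mu_1\nabla_yG+2\mu_2(y-p).
\]
In case (b), the two terms of $\nabla_yf$ have a nonnegative inner product, so each has norm at most $c$. Then $|2\mu_1-1|\le(1+2K)c$. In case (c), $|\mathcal Lf|\le1/2$ gives $\mu_1>0$ and $\mu_1(2+|\nabla_yG|)\le3/2$.

In both cases, $0<\mu_1\le3/4$ and $2\mu_2|y-p|\le2$. By \eqref{eq:mu}, the first inequality gives $1/2<u\le\sqrt7/2$. Hence $\mu_2>1/6$ and $|y-p|>\sqrt{G/2}>7$. This contradicts the second inequality.
\end{proof}

In particular, consider a plain trail at times $t\asymp T$ with $\dot p=O(1)$ and $\ddot p=O(1/w)$. It is $O(1)$-smooth, and $|\nabla f|=\Omega(1)$ by (b).

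\subsection{Gadgets}

\begin{definition}
A \emph{gadget} of scale $T$ and widths $W_1,W_2$ is a function $f=f_\xi$ on $[2T,3T]\times\R^2$ that depends on a random seed $\xi$. For every seed we require:
\begin{itemize}[noitemsep]
\item $f$ is $O(1)$-smooth, $|\nabla f|=\Omega(1)$, and $|f|\le t$;
\item $f=t$ unless $|y_1|\le W_1$ and $|y_2|\le W_2$;
\item at $t=2T$ and at $t=3T$, the values and gradients of $f$ are those of a plain trail at rest. Its center is $0$ at $t=2T$, and is some point $P$, the \emph{endpoint}, at $t=3T$.
\end{itemize}
\end{definition}

\begin{definition}\label{def:hiding}
A gadget is \emph{$Q$-hiding} if there is a joint distribution of two seeds $\xi,\xi'$ and two closed sets $\Phi,\Phi'$ such that:
\begin{itemize}[noitemsep]
\item $\xi$ has the law of the seed, and exchanging $(\xi,\Phi)$ with $(\xi',\Phi')$ preserves the joint law;
\item $f_\xi=f_{\xi'}$ outside $\Phi\cup\Phi'$;
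\item at the final time, $\Phi$ contains the disc of radius $w$ around the endpoint of $f_\xi$;
\item $\Pr(x\in\Phi'\mid\xi)\le1/Q$ for all $x$ and $\xi$.
\end{itemize}
\end{definition}

Primes on random objects always refer to the second copy. A disc $D$ of radius $O(w)$ is covered by $O(1)$ discs of radius $w$. So the last two conditions give
\begin{equation}\label{eq:endpoint}
\Pr(P'\in D\mid\xi)=O(1/Q).
\end{equation}

\subsection{Placing a gadget in a pit}

Let $\alpha\in[1/2,2/3]$ and $q=h^\alpha$. Suppose that we have an $\tOm(q)$-hiding \emph{inner gadget} $f^{\rm in}$ of scale $h$, with widths $W_1=O(h)$ and $W_2=O(q^2/\sqrt h)$. Put
\begin{equation}\label{eq:T}
T=\max\{h^2/q,\ hq^{2/3}\},\qquad\ell=\sqrt{qT}.
\end{equation}
These definitions give $W_2=O(h)$ and
\begin{equation}\label{eq:relations}
w\ll h\le\ell,\qquad h^2W_2=O(qw^3),\qquad\ell^2=qw^2,\qquad\frac{\ell}{hw}\le\frac1q .
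\end{equation}

We define a random function, the \emph{module}, on any time interval $[t_*,t_*+10\ell]\subseteq[2T,3T]$. Its center starts at $0$; later we translate it. Write $\tau=t-t_*$. For half-widths $A(\tau),B(\tau)\ge0$, let
\begin{align*}
e&=(|y_1|-A)_+^2+(|y_2|-B)_+^2+(h-\tau)_+^2+(\tau-9\ell)_+^2,\\
G&=2\tau+\sm(2t_*,4e).
\end{align*}
The \emph{pit} is the set $\{G<2t\}$. It lies in $\{\sqrt e\le3w/2\}$, and in it $G\ge8e/3$. Its \emph{floor} is the set $\{e=0\}$, where $G=2\tau$. Everywhere, $h\le G\le2t$.

Initially $A=B=0$ and $p=0$. The parameters then follow the schedule below, in which all random choices are independent. Except in phase 2, $f$ is given by \eqref{eq:trail}.
\begin{enumerate}
\item For $\tau\in[h,2h]$, $A$ moves to $W_1+h+10w$, and $B$ moves to $W_2+10w$.
\item For $\tau\in[2h,3h]$, we set $f=f^{\rm in}(\tau,y)-t_*$ on the floor, and $f=G-t$ elsewhere. At the end, $p$ is the endpoint $P_0$ of the inner gadget.
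\item For $\tau\in[3h,4h]$, $p$ moves to a uniformly random point $P_1\in[-h,h]\times[-w,w]$.
\item For $\tau\in[4h,5h]$, $B$ moves to $10w$.
\item For $\tau\in[5\ell,6\ell]$, $A$ moves to $A+\ell$. The floor is now a wide thin plate.
\item For $\tau\in[6\ell,7\ell]$, $p_1$ moves to $p_1+v$, where $v$ is uniform in $[0,\ell]$.
\item Choose $\tau_0$ uniformly in $[7\ell,8\ell]$. The velocity $\dot p_2$ moves from $0$ to $1$ during $[\tau_0,\tau_0+w]$, and back to $0$ during $[9\ell-w,9\ell]$. This takes the trail out through the top of the plate.
\end{enumerate}
At both ends of its interval, the module is a plain trail at rest.

\begin{lemma}\label{lem:module}
The module has the following properties.
\begin{enumerate}[label=(\roman*),noitemsep]
\item It is $O(1)$-smooth, $|\nabla f|=\Omega(1)$, and $|f|\le t$.
\item In the coordinates $(\tau,y)$, the set $\{f\ne t\}$ lies in a closed set of diameter $O(\ell)$ and volume $O(qw^3)$. This set depends on the seed but not on $t_*$.
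\item It is $\tOm(q)$-hiding, in the sense of Definition~\ref{def:hiding}.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The parameters $A,B,p$ have first derivatives $O(1)$ and second derivatives $O(1/w)$. Hence $|\nabla e|=O(\sqrt e)$, and $\nabla^2e=O(1)$ where $e=O(T)$. By the smoothness rule, $G$ is $O(1)$-smooth. Also $|\nabla G|=O(\sqrt G)$, since $G\ge8e/3$ in the pit. A second use of the rule shows that \eqref{eq:trail} is $O(1)$-smooth.

In phase 2, both formulas equal $\tau-t_*$ on the floor near its sides. At $\tau=2h$ and $\tau=3h$, they agree with \eqref{eq:trail} to first order. So $f$ is $O(1)$-smooth. The bound $|f|\le t$ follows from $G\le2t$ and $|f^{\rm in}|\le\tau$.

For the gradient bound we go through the regions.
\begin{itemize}
\item For $\tau\le h$ we have $e\ge|y|^2$, so $G\ge2|y|^2$ in the pit. There $\sm(G,|y|^2)=|y|^2=\sm(2t,|y|^2)$. Thus $f$ coincides with the plain trail at these times.
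\item On the floor in phase 2, we use the bound for the inner gadget.
\item At all other points with $\tau\ge h$ where $f=G-t$, condition (a) of Lemma~\ref{lem:gradient} holds, because $\partial_te\ge-O(|\nabla_ye|)$. It remains to treat the tube.
\item In phase 1 we have $p=0$, $|\partial_te|=O(|\nabla_ye|)$ and $\langle\nabla_ye,y\rangle\ge0$. So (b) holds.
\item In phases 3--6, and in phase 7 until $p_2$ reaches $7w$, the tube lies in the floor. There $G=2\tau$, so (b) holds. The same is true between these phases.
\item While $7w\le p_2\le15w$ in phase 7, we have $\dot p=(0,1)$. In the tube, $\partial_tG=2$, $\partial_{y_1}G=0$ and $\partial_{y_2}G\ge0$. So (c) holds.
\item Once $p_2\ge15w$ in phase 7, the tube misses the pit and the trail is plain.
\end{itemize}

(ii) Take the union of $\{\sqrt e\le3w/2\}$ with $\{|y-p|\le3w\}$, omitting the second set in phase 2. Its volume is $O(h^2(W_2+w)+\ell^2w+\ell w^2)$, which is $O(qw^3)$ by \eqref{eq:relations}.

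(iii) Couple the inner seeds as in Definition~\ref{def:hiding}, and choose $P_1,v,\tau_0$ independently in the two copies. Let $\Phi$ be the union of the inner set and the tube for $\tau\ge3h$. Since $G$ is not random, the two functions agree outside $\Phi\cup\Phi'$.

Condition on the first seed, and fix a point $(\tau,y)$. The inner set of the second copy contains it with probability $\tO(1/q)$. We bound the probability that the second tube contains it.

In phase 3, this tube has radius $O(\sqrt h)$ and center $(1-\lambda)P_0'+\lambda P_1'$. If $\lambda\le1/2$, condition on $P_1'$ and apply \eqref{eq:endpoint} to the inner gadget. If $\lambda>1/2$, condition on $P_0'$; the probability is then $O(h/(hw))$. Both bounds are $\tO(1/q)$.

For $4h\le\tau\le\tau_0'$, the tube lies in the floor and has radius $O(\sqrt\ell)$. Its center is $P_1'$ plus an independent vector. This case contributes $O(\ell/(hw))=O(1/q)$.

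For $\tau>\tau_0'$, the tube has radius at most $3w$. The second coordinate of its center is $\min\{\tau,9\ell\}-\tau_0'+O(w)$. So, given $P_1'$, each of $v'$ and $\tau_0'$ must lie in a fixed interval of length $O(w)$. This case contributes $O(w^2/\ell^2)=O(1/q)$.
\end{proof}

\subsection{Chaining the pits}

\begin{lemma}\label{lem:chain}
Let $q$ and $T$ be as in \eqref{eq:T}, or let $q=1$ and let $T$ be arbitrary. Put $m=\lfloor w/q^{2/3}\rfloor$ and $s=T/(4m)\asymp q^{2/3}w$. For all reals $m_1,m_2\ge1$ with $m_1m_2=m$, there is an $\tOm(mq)$-hiding gadget of scale $T$ and widths $O(sm_1)$, $O(sm_2)$.
\end{lemma}

\begin{proof}
\emph{An unpredictable walk.} As in \citet{HM}, we add up independent motions at all dyadic scales. For $0\le i\le\log_2m$, let $u_i=\min\{2^i,m_1\}$. For $r\ge1$, let $\zeta_{i,r}$ be independent and uniform in $[0,u_i]\times[0,2^i/u_i]$, and let $\zeta_{i,0}=0$. Let $S_i$ be the piecewise linear function with $S_i(r2^i)=\zeta_{i,r}$, and put
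\[
S=\frac1{1+\log_2m}\sum_iS_i .
\]
Then $S$ is $O(1)$-Lipschitz, is linear between consecutive integers, and takes values in $[0,m_1]\times[0,m_2]$.

For an integer $a$, the restriction of $S$ to $[0,a]$ depends only on the $\zeta_{i,r}$ with $(r-1)2^i<a$. Given these variables,
\begin{equation}\label{eq:walk}
\text{the density of $S(\beta)$ is $\tO(1/(\beta-a))$, for every real $\beta\in[a+\tfrac12,m]$.}
\end{equation}
To see this, take the largest $i\ge0$ with $2^i\le\max\{1,(\beta-a)/2\}$. Let $r2^i$ be the multiple of $2^i$ nearest to $\beta$, rounding ties upward. Then $(r-1)2^i\ge a$. The variable $\zeta_{i,r}$ has coefficient at least $1/2$ in $S_i(\beta)$, and it is uniform on a rectangle of area $2^i\ge(\beta-a)/4$.

\emph{The gadget.} Divide $[2T,3T]$ into $m$ \emph{rooms} of length $4s$. In room $a$, place an independent module. It starts at a uniformly random time in the second quarter of the room, with its center at $sS(a)$. It fits in the room because $\ell\ll s$. Write $sS(a)+E_a$ for its endpoint, and put $E_0=0$. If $q=1$, we omit the modules and put $E_a=0$.

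Between the modules we use a plain trail. During the first quarter of room $a$, its center moves from $sS(a-1)+E_{a-1}$ to $sS(a)$. Otherwise it is at rest. These moves have length $O(s)$, so $\dot p=O(1)$ and $\ddot p=O(1/w)$. By Lemma~\ref{lem:module}, we obtain a gadget with the stated widths.

\emph{The coupling.} Choose $a\in\{1,\dots,m\}$ uniformly. The two copies share the $\zeta_{i,r}$ with $(r-1)2^i<a$, the start times of modules $1,\dots,a$, and the seeds of modules $1,\dots,a-1$. Couple module $a$ by Lemma~\ref{lem:module}(iii), and choose everything else independently. Let $\Phi$ consist of the set given by module $a$, and the closure of the part of $\{f\ne t\}$ that comes after this module. If $q=1$, take the part after the first quarter of room $a$. The first three conditions of Definition~\ref{def:hiding} then hold.

Condition on $\xi$ and $a$, and fix a point $x$ in room $b$. If $b<a$, then $x\notin\Phi'$. For $b\ge a$ we claim that
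\begin{equation}\label{eq:touch}
\Pr(x\in\Phi'\mid\xi,a)=\tO\Bigl(\frac1{q(b-a+1)}\Bigr).
\end{equation}
For $b=a$ this is trivial if $q=1$. Otherwise it follows from Lemma~\ref{lem:module}(iii), and from \eqref{eq:endpoint} applied to $E_a'$.

Let $b>a$. By \eqref{eq:walk}, the start of module $b$, as a point of $\R^3$, has density $\tO(1/(s^3(b-a)))$. It is independent of the seed of that module. By Lemma~\ref{lem:module}(ii), the module contributes
\[
\tO\Bigl(\frac{qw^3}{s^3(b-a)}\Bigr)=\tO\Bigl(\frac1{q(b-a)}\Bigr).
\]
Outside the module, the center at the time of $x$ is $sS'(\beta)$ plus a vector independent of $S'$. Here $\beta\in[b-1,b]$ depends only on $x$. If $\beta\ge a+1/2$, then by \eqref{eq:walk} the tube contributes $\tO(w^2/(s^2(b-a)))$, and $w^2/s^2=O(1/q)$. Otherwise $b=a+1$, and $E_a'$ has coefficient at least $1/2$ in the center. Then we use \eqref{eq:endpoint} again, or the trivial bound if $q=1$.

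This proves \eqref{eq:touch}. Averaging over $a$ gives $\Pr(x\in\Phi'\mid\xi)=\tO(1/(mq))$.
\end{proof}

Call $\alpha$ \emph{hard} if the following holds for all large $T$. Whenever $W_1,W_2\ge T^{2\alpha-1/2}$ and $W_1W_2=T^{2\alpha+1/2}$, there is an $\tOm(T^\alpha)$-hiding gadget of scale $T$ and widths $O(W_1)$, $O(W_2)$.

\begin{lemma}\label{lem:hard}
There are hard exponents in $[1/2,\alpha^*)$ arbitrarily close to $\alpha^*$.
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:chain}, define $\alpha_+$ by $T^{\alpha_+}=q^{1/3}w$. Then $mq\asymp T^{\alpha_+}$, $s\asymp T^{2\alpha_+-1/2}$ and $ms^2\asymp T^{2\alpha_++1/2}$. So $\alpha_+$ is hard. The case $q=1$ shows that $1/2$ is hard.

A hard exponent $\alpha\in[1/2,2/3]$ supplies an inner gadget, with widths $O(h)$ and $O(h^{2\alpha-1/2})$. By \eqref{eq:T}, the next hard exponent is
\[
\alpha_+=\frac12+\frac{\alpha}{\max\{6-3\alpha,\ 3+2\alpha\}}.
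\]
This sends $1/2$ to $11/18$. For $\alpha\ge3/5$ it equals $1/2+\alpha/(3+2\alpha)$. By \eqref{eq:alpha}, this increasing map has $\alpha^*$ as its only positive fixed point, and $\alpha<\alpha_+<\alpha^*$ for $3/5\le\alpha<\alpha^*$. So the iterates increase to $\alpha^*<2/3$.
\end{proof}

\subsection{Winding the gadget into a cube}

Fix a hard exponent $\alpha\in[1/2,\alpha^*)$. Let $n=CT^{(4\alpha+3)/6}$ and $W=n^2/T$. Then $nW\asymp T^{2\alpha+1/2}$ and $W\asymp T^{4\alpha/3}$. So, if the constant $C$ is large, there is an $\tOm(T^\alpha)$-hiding gadget with widths $n/2$ and $W/8$. Moreover
\begin{equation}\label{eq:helix}
w\ll W\ll n\ll T,\qquad(n/W)^2\ll w,\qquad n\ll W^2 .
\end{equation}

\paragraph{The ramp.} For $t\in\R$, $|y_1|\le n$ and $|y_2|\le W/4$, define
\[
\Gamma(t,y)=\Bigl((3n+y_1)\cos\frac{2\pi t}n,\ (3n+y_1)\sin\frac{2\pi t}n,\ \frac{Wt}n+y_2\Bigr).
\]
We call its image the \emph{ramp}, and use $(t,y)$ as coordinates on it. The map $\Gamma$ is injective. Both it and its inverse have first derivatives $O(1)$ and second derivatives $O(1/n)$.

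\paragraph{The background.} Use cylindrical coordinates $(\varrho,\vartheta,x_3)$ on $\R^3$, with the angle $\vartheta$ measured in $\R/\Z$. Fix a smooth $1$-periodic function $\phi$ with $\phi(u)=u$ on $[-1/4,1/4]$. Fix a smooth function $\kappa$ that is supported in $[1,5]$ and equals $1$ on $[2,4]$. Put
\[
\bar t=\frac nWx_3-n\,\kappa(\varrho/n)\,\phi(x_3/W-\vartheta)=\frac Tnx_3+O(n).
\]
This function equals $t$ on the ramp. Its horizontal gradient is $O(1)$, its full gradient is $O(n/W)$, and its Hessian is $O(1)$.

Let $g(x)$ be the distance from $x$ to the point of the helix $\Gamma(\R\times\{0\})$ at the same height. Off the helix, the horizontal gradient of $g$ has norm $1$, and $|\partial_3g|\le6\pi n/W$. Its Hessian is $O((n/W)^2/g+n/W^2)$. On the ramp,
\begin{equation}\label{eq:g}
g^2=y_1^2+12n(3n+y_1)\sin^2(\pi y_2/W)\ge|y|^2 .
\end{equation}
All points with $g\le w$ lie on the ramp.

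Let $\Lambda(u)=0$ for $u\le0$, and let $\Lambda$ have derivative $\min\{1,u/w\}$ for $u\ge0$. The \emph{background} is
\[
F=\bar t+\Lambda(g+2T-2\bar t).
\]
Let $\lambda\in[0,1]$ denote the derivative of $\Lambda$ at $g+2T-2\bar t$. Then $\nabla F=(1-2\lambda)\nabla\bar t+\lambda\nabla g$. On the ramp, $F=t$ for $t\ge3T/2$.

\paragraph{The hard function.} Define $f=F$ off the ramp. On the ramp, define
\[
f=
\begin{cases}
-t+\sm(F+t,\ |y|^2)&t\le2T,\\
\text{the gadget}&2T\le t\le3T,\\
-t+\sm\bigl(2t,\ |y-P|^2+(t-3T)^2\bigr)&t\ge3T.
\end{cases}
\]
The first line is a trail with $p=0$ and height $G=F+t\in[T,4T]$. The last line closes the trail. It equals $t$ outside the \emph{cap}, by which we mean the closed ball of radius $4w$ around $(3T,P)$ in ramp coordinates.

\begin{lemma}\label{lem:final}
The function $f$ is $O(1)$-smooth on $\R^3$, and $f(0)-\inf f\le7T$. For some constant $c>0$, all its $c$-stationary points lie in the cap. So do all $c$-KKT points of its restriction to $[-6n,6n]^3$.
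\end{lemma}

\begin{proof}
\emph{Smoothness and values.} The formulas agree to first order where they meet, and $f=F$ near the sides of the ramp. By \eqref{eq:helix}, $F$ has Hessian $O(1)$ where $g\ge w/2$. Where $g\le w/2$ and $t\le2T$, we have $f=-t+|y|^2$ by \eqref{eq:g}. So the singularity of $g$ plays no role.

By the smoothness rule, $f$ is $O(1)$-smooth in ramp coordinates. There $|\nabla f|=O(w)$; for the gadget, this follows from smoothness and $|f|\le t$. Since $w\ll n$, the change of coordinates preserves $O(1)$-smoothness.

We have $F\ge\max\{\bar t,\,2T-\bar t-w\}\ge0$. Wherever $f\ne F$, we have $f\ge-t\ge-4T$. Finally, $f(0)\le3T$.

\emph{The tube for $t\le2T$.} Near $y=0$ we have $\partial_tf=-1$. Elsewhere in the tube, $|y|\le3w\ll W$, so differentiating \eqref{eq:g} gives $\langle y,\nabla_y(g^2)\rangle\ge g^2$. Hence $\langle y,\nabla_yg\rangle\ge|y|/2$ and $|\nabla_yg|\ge1/2$. Since $\partial_tG=2-2\lambda$ and $\nabla_yG=\lambda\nabla_yg$, condition (b) of Lemma~\ref{lem:gradient} holds. The gadget has $|\nabla f|=\Omega(1)$ by definition. Outside the cap, it remains to consider points where $f=F$.

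\emph{The background for $\varrho\le5n$.} The vector field $Y=\frac1n\partial_\vartheta+\frac Wn\partial_3$ has norm $O(1)$ here, and equals $\partial_t$ on the ramp. It satisfies $Y\bar t=1$ and $Yg=0$, so $YF=1-2\lambda$. If $|1-2\lambda|$ is below a small constant, then the horizontal gradient of $F$ has norm at least $1/4$. In either case $|\nabla F|=\Omega(1)$.

\emph{The background for $\varrho\ge5n$.} Here $\bar t=nx_3/W$. The derivative of $F$ in the horizontal direction toward the helix is $-\lambda$. If $\lambda\le1/100$, then $\partial_3F\ge(0.98-0.06\pi)n/W\ge1$. So one of these two directions, toward the helix or straight down, decreases $F$ at a constant rate.

\emph{The boundary of the cube.} On the bottom face $\lambda=1$, and on the top face $f=\bar t$. For $\varrho\ge5n$, the direction toward the helix is always feasible. The downward direction is needed only when $\lambda\le1/100$, and then it is feasible too. A boundary point with $\varrho\le5n$ lies in the interior of the top or bottom face. On the top face, $-Y$ is feasible and $Yf=1$. On the bottom face, $Y$ is feasible and $Yf=-1$. This also holds in the tube, because $YG=0$ there.
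\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Take the coupling of Definition~\ref{def:hiding}, and let $f,f'$ be the two resulting functions on $\R^3$. Add the caps to $\Phi$ and $\Phi'$, and map these sets to $\R^3$ by $\Gamma$. Then $f=f'$ outside the closed set $\Phi\cup\Phi'$. By \eqref{eq:endpoint}, we still have $\Pr(x\in\Phi'\mid\xi)=\tO(T^{-\alpha})$ for all $x$.

Consider an algorithm that makes $N$ queries and finds a $c$-stationary point, or a $c$-KKT point on $[-6n,6n]^3$, with probability at least $2/3$. We may assume that it queries its output. By averaging, we can fix its random bits so that it succeeds with probability at least $2/3$ over $f$.

Run it on both $f$ and $f'$. The oracle is local, so the two runs make the same queries up to and including the first query in $\Phi\cup\Phi'$. By Lemma~\ref{lem:final}, such a query exists with probability at least $2/3$. By symmetry, with probability at least $1/3$ it exists and lies in $\Phi'$. But the $N$ queries of the run on $f$ are determined by $\xi$. Hence $1/3\le N\cdot\tO(T^{-\alpha})$, that is, $N=\tOm(T^\alpha)$.

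Finally we rescale. Let $L\ge1$ be the smoothness constant of Lemma~\ref{lem:final}. The function $x\mapsto\sigma^2f(x/\sigma)/L$ is $1$-smooth. For $\eps=c\sigma/L$, its $\eps$-stationary and $\eps$-KKT points correspond to the $c$-stationary and $c$-KKT points of $f$.
\begin{itemize}
\item With $\sigma=1/\sqrt{7T}$ we obtain an instance of the unconstrained problem. Here $T\asymp\eps^{-2}$, so $N=\tOm(\eps^{-2\alpha})$.
\item With $\sigma=1/(12n)$ and a translation, we obtain an instance of the constrained problem. Here $n\asymp1/\eps$, so $N=\tOm(\eps^{-6\alpha/(4\alpha+3)})$.
\end{itemize}
By Lemma~\ref{lem:hard}, we can take $\alpha$ arbitrarily close to $\alpha^*$. The theorem follows from $2\alpha^*=\gamma$ and \eqref{eq:alpha}.\qed

\begin{thebibliography}{99}

\bibitem[Aaronson(2006)]{Aa}
Scott Aaronson.
Lower bounds for local search by quantum arguments.
\emph{SIAM Journal on Computing}, 35(4):804--824, 2006.

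\bibitem[Aldous(1983)]{Al}
David Aldous.
Minimization algorithms and random walk on the $d$-cube.
\emph{Annals of Probability}, 11(2):403--413, 1983.

\bibitem[Benjamini et~al.(1998)]{BPP}
Itai Benjamini, Robin Pemantle, and Yuval Peres.
Unpredictable paths and percolation.
\emph{Annals of Probability}, 26(3):1198--1211, 1998.

\bibitem[Bubeck and Mikulincer(2020)]{BM}
S\'ebastien Bubeck and Dan Mikulincer.
How to trap a gradient flow.
In \emph{Conference on Learning Theory (COLT)}, pages 940--960, 2020. arXiv:2001.02968.

\bibitem[Carmon et~al.(2020)]{CDHS}
Yair Carmon, John~C. Duchi, Oliver Hinder, and Aaron Sidford.
Lower bounds for finding stationary points I.
\emph{Mathematical Programming}, 184:71--120, 2020.

\bibitem[Chewi et~al.(2023)]{CBS}
Sinho Chewi, S\'ebastien Bubeck, and Adil Salim.
On the complexity of finding stationary points of smooth functions in one dimension.
In \emph{Algorithmic Learning Theory (ALT)}, pages 358--374, 2023.

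\bibitem[H\"aggstr\"om and Mossel(1998)]{HM}
Olle H\"aggstr\"om and Elchanan Mossel.
Nearest-neighbor walks with low predictability profile and percolation in $2+\epsilon$ dimensions.
\emph{Annals of Probability}, 26(3):1212--1231, 1998.

\bibitem[Hollender and Zampetakis(2025)]{HZ}
Alexandros Hollender and Manolis Zampetakis.
The computational complexity of finding stationary points in non-convex optimization.
\emph{Mathematical Programming}, 213:281--341, 2025. arXiv:2310.09157.

\bibitem[Lyons(1992)]{L}
Russell Lyons.
Random walks, capacity and percolation on trees.
\emph{Annals of Probability}, 20(4):2043--2088, 1992.

\bibitem[Vavasis(1993)]{V}
Stephen~A. Vavasis.
Black-box complexity of local minimization.
\emph{SIAM Journal on Optimization}, 3(1):60--80, 1993.

\bibitem[Zhang(2006)]{Z}
Shengyu Zhang.
New upper and lower bounds for randomized and quantum local search.
In \emph{Symposium on Theory of Computing (STOC)}, 2006. arXiv:quant-ph/0603034.

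\bibitem[Zhou et~al.(2025)]{ZHTS}
Huanjian Zhou, Andi Han, Akiko Takeda, and Masashi Sugiyama.
The adaptive complexity of finding a stationary point.
In \emph{Conference on Learning Theory (COLT)}, 2025. arXiv:2505.09045.

\bibitem[Zhou et~al.(2026)]{ZSS}
Huanjian Zhou, Masashi Sugiyama, and Taiji Suzuki.
Finding stationary points under higher-order smoothness: Trapping algorithms and first-order lower bounds.
arXiv:2610.02791, 2026.

\end{thebibliography}

\end{document}
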